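# Kraichnan noise regularizes the three-dimensional Euler and Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the incompressible Euler and Navier–Stokes equations on $\mathbb T^d$, $d\ge3$, advected by a Kraichnan noise with small Hölder exponent. The noise acts either by transport or by circulation-preserving Lie transport, which includes vortex stretching. For Hölder data we prove local existence, and pathwise uniqueness among all bounded weak solutions. The solution is global with high probability if the noise is strong, and with positive probability for every datum and every noise strength. All bounds are uniform in the viscosity $\nu\ge0$, and the inviscid limit holds. For $\nu>0$, finitely many noise modes give global smooth solutions with high probability.

## 1. Introduction

### 1.1 The question and the equation

Constantin and Iyer [CI] represent a Navier–Stokes flow as the average of an inviscid evolution along noisy trajectories. Iyer and Novikov [IN] asked how much regularization survives without the exact average. For Burgers' equation they showed that an average of $N$ copies can shock, and that frequent resetting prevents this with high probability. They proposed the three-dimensional problem: does such a random system have global solutions with nonzero probability, for arbitrary data?

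Their noise is constant in space, so a single copy is just a randomly translated inviscid flow. We show that for a suitable position-dependent noise one copy suffices, with no averaging and no resetting. Formally the system is
$$dX_t=u(t,X_t)\,dt+\sum_m\xi_m(X_t)\circ dB^m,\qquad u(t)=P\big[(\nabla X_t^{-1})^{T}\,u_0\circ X_t^{-1}\big].$$
Here the $B^m$ are independent Brownian motions, and $P$ is the orthogonal projection onto mean-zero divergence-free fields on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$.

We work with the Eulerian form of this system. It is the case $\beta=1$, $\nu=0$ of
$$du+P\operatorname{div}(u\otimes u)\,dt+\sum_mL_mu\circ dB^m=\nu\Delta u\,dt,\qquad u(0)=u_0, \tag{1}$$
where $L_m=L_{\xi_m}$ and
$$L_\xi u=P\Big[(\xi\cdot\nabla)u+\beta\sum_ju^j\nabla\xi^j\Big]=P\Big[(\xi\cdot\nabla)u-\beta\sum_j\xi^j\nabla u^j\Big]. \tag{2}$$
The value $\beta=1$ is Holm's Lie transport noise [Ho]. The value $\beta=0$ is the energy-preserving transport noise. We treat both.

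**The noise.** Fix an intensity $\kappa>0$, an exponent $\alpha\in(0,\frac14]$ and a cutoff $K\in[1,\infty]$. For $k\in\mathbb Z^d\setminus\{0\}$ put
$$\theta_k^2=\kappa\,\alpha\,|k|^{-d-2\alpha}\,\mathbf 1_{|k|\le K}.$$
For each pair $\pm k$ with $|k|\le K$, and each $e$ in a fixed orthonormal basis of $k^\perp$, take the two fields $\sqrt2\,\theta_ke\cos(k\cdot x)$ and $\sqrt2\,\theta_ke\sin(k\cdot x)$. These are the $\xi_m$, and $k_m$ denotes the wave vector of $\xi_m$.

For $K=\infty$ this is the Kraichnan noise of spatial regularity $C^{\alpha-}$, normalized so that its pointwise variance is comparable to $\kappa$. As usual, (1) is understood in Itô form (Section 2).

We call $(\nu,K)$ **admissible** if
$$\nu\ge\kappa K^{-2\alpha}.$$
For $K=\infty$, every $\nu\ge0$ is admissible. For $\nu>0$, every large finite $K$ is admissible.

### 1.2 Results

**Theorem 1.** Let $d\ge3$, $0<\gamma<\gamma'<1$ and $p\ge1$. There are $\alpha_0,b,C>0$, depending only on these numbers, with the following property. Let $\alpha\le\alpha_0$, $\beta\in\{0,1\}$ and $\kappa>0$. Let $(\nu,K)$ be admissible and let $u_0=Pu_0\in C^{\gamma'}$.

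**(a) Existence and uniqueness.** There are a stopping time $\tau>0$ and a solution $u\in C([0,\tau);C^\gamma)$ of (1), such that $\sup_{t<\tau}\|u(t)\|_\infty=\infty$ on $\{\tau<\infty\}$. If $v$ is any weak solution up to a finite stopping time $\sigma$, with $\sup_{t\le\sigma}\|v(t)\|_\infty<\infty$ a.s., then a.s. $\sigma<\tau$ and $v=u$ on $[0,\sigma]$.

**(b) Strong noise.** Let $\varepsilon\in(0,1)$ and $\kappa\ge C\varepsilon^{-1/p}\|u_0\|_{C^{\gamma'}}$. With probability at least $1-\varepsilon$, we have $\tau=\infty$ and
$$\|u(t)\|_{C^\gamma}\le C\varepsilon^{-1/p}e^{-b\kappa t}\|u_0\|_{C^{\gamma'}}\qquad\text{for all }t\ge0 .$$

**(c) Arbitrary data and arbitrary intensity.** If $K=\infty$, then
$$\mathbb P(\tau=\infty)\ \ge\ \tfrac14\exp\Big(-C\alpha^{-1}\big(1+\|u_0\|_{C^{\gamma'}}/\kappa\big)^{2+(d+1)/\gamma}\Big).$$

**(d) Smoothness.** If $K<\infty$, then $u\in C((0,\tau);C^\infty)$. If also $u_0$ is smooth, then $u\in C([0,\tau);C^\infty)$.

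The next theorem identifies the Euler solution as a limit of classical solutions. It also gives the analogue of the limit $N\to\infty$ in [IN]. Put
$$c_0=\frac{d^2-3}{d(d+2)},\qquad c_1=\frac{d-1}{d}.$$

**Theorem 2.** In the setting of Theorem 1, let $(u,\tau)$ be the Euler solution, that is, the one with $(\nu,K)=(0,\infty)$. Let $T,\varepsilon>0$.

**(a)** Let $(u',\tau')$ be the solution for an admissible pair $(\nu,K)$, driven by the same Brownian motions. As $\nu\to0$,
$$\mathbb P\Big(T<\tau\wedge\tau',\ \sup_{t\le T}\|u'-u\|_{C^\gamma}<\varepsilon\Big)\to\mathbb P(T<\tau).$$

**(b)** Suppose the deterministic Navier–Stokes equation with datum $u_0$ and viscosity $\bar\nu=c_\beta|\mathbb S^{d-1}|\kappa/4$ has a smooth solution $\bar u$ on $[0,T]$. As $\alpha\to0$,
$$\mathbb P\Big(T<\tau,\ \sup_{t\le T}\|u-\bar u\|_{C^\gamma}<\varepsilon\Big)\to1 .$$

Take $\beta=1$, $\kappa=C\varepsilon^{-1/p}M$ and $K=\max\{1,(\kappa/\nu)^{1/(2\alpha)}\}$ in Theorem 1(b),(d), and apply the curl. This gives the following.

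**Corollary 3.** Let $\nu,M>0$ and $\varepsilon,\gamma'\in(0,1)$. There are finitely many divergence-free trigonometric fields $\xi_m$ on $\mathbb T^3$ such that
$$d\omega+(u\cdot\nabla\omega-\omega\cdot\nabla u)\,dt+\sum_m(\xi_m\cdot\nabla\omega-\omega\cdot\nabla\xi_m)\circ dB^m=\nu\Delta\omega\,dt,\qquad \omega=\operatorname{curl}u,$$
has a global smooth solution with probability at least $1-\varepsilon$, for every smooth $u_0=Pu_0$ with $\|u_0\|_{C^{\gamma'}}\le M$. The intensity $\kappa$ does not depend on $\nu$, and the number of modes grows polynomially in $1/\nu$.

Theorem 1 also gives anomalous dissipation. For $\beta=0$, $K<\infty$ and smooth data, the $L_m$ are skew-adjoint and the usual energy identity holds. So on the event in (b), uniformly in $\nu$,
$$2\nu\int_0^T\|\nabla u\|_2^2\,dt\ \ge\ \|u_0\|_2^2-C^2\varepsilon^{-2/p}e^{-2b\kappa T}\|u_0\|_{C^{\gamma'}}^2 .$$

### 1.3 Previous results, and what is new

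**Navier–Stokes.** Building on Galeati's scaling limit [Ga], Flandoli and Luo [FL] proved global regularity with high probability for a noise that transports vorticity without stretching it. Agresti treated $\beta=0$, first with hyperviscosity [A1] and then with the usual Laplacian [A2]. For $\beta=1$ the best result is that of Agresti, Butori and Luongo [ABL]. It requires a dissipation stronger than the Laplacian, for example by a logarithm, and leaves the Navier–Stokes equation itself open. In all of these works the viscosity is fixed before the noise is chosen.

**Euler.** Hölder continuous weak solutions are not unique in three dimensions [Is], and smooth transport noise does not restore uniqueness [HLP]. Kraichnan noise gives uniqueness in two dimensions [CM, BG]. In three dimensions, Bagnara, Grotto and Maurelli [BGM] proved a mean-square Sobolev regularization for the linear vector advection equation; see [GGM] for scalars. Blow-up has been prevented by noises that are not advective [GV, BMX], and delayed up to a fixed time by a nonlocal "pseudo-transport" noise [JR].

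**To my knowledge, the following results are new.**

1. Well-posedness of the three-dimensional Euler equations by an advective noise, including uniqueness of bounded weak solutions and global existence.
2. Prevention of blow-up by Lie transport noise for the true Navier–Stokes equations.
3. One noise that works for every viscosity, and the resulting inviscid limit.
4. Global existence with positive probability for all data under one fixed advective noise. This answers the question of [IN] for the single-flow system (1). Their reset $N$-copy system is not treated here.

The exponent $\alpha$ must be small, and we do not compute $\alpha_0$. Our data are Hölder continuous, whereas [A2, ABL] allow some unbounded data. We claim neither almost sure global existence nor anything about deterministic regularity.

### 1.4 The idea

At frequency $\lambda$, the noise modes with $|k|\gg\lambda$ act as a viscosity of size $\kappa\lambda^{-2\alpha}$. About $1/\alpha$ octaves of the noise contribute to it. We show that every other effect, including stretching and fluctuations, is dominated by boundedly many octaves. These effects are therefore smaller by a factor $\alpha$. This holds in every $L^q$ with $q$ even, and it yields a parabolic estimate for the inviscid equation.

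Small $\alpha$ is the perturbative regime of Gawędzki and Kupiainen [GK]. The use of the Itô corrector as a dissipation comes from [Ga, FL], and the use of high time integrability from [A1]. Double commutators for Lie transport noise appear in [CFH].

## 2. Preliminaries

The substitution $u(t)=\kappa v(\kappa t)$ replaces $(\kappa,\nu,u_0)$ by $(1,\nu/\kappa,u_0/\kappa)$. **From now on $\kappa=1$ and $(\nu,K)$ is admissible.** Unless stated otherwise, constants do not depend on $\alpha,\nu,K$. The filtration satisfies the usual conditions, and the measure on $\mathbb T^d$ is normalized. For $R\ge1$, summing over dyadic shells gives
$$\sum_{|k|\le R}\theta_k^2|k|^2\le C\alpha R^{2-2\alpha},\qquad \sum_{|k|>R}\frac{\theta_k^2}{|k|}\le C\alpha R^{-1-2\alpha},\qquad \alpha\sum_{|k|>R}|k|^{-d-2\alpha}\asymp R^{-2\alpha}. \tag{3}$$
Only the last sum is not small with $\alpha$.

**The Itô corrector.** The symbol of $P$ is $P_n=I-nn^T/|n|^2$, with $P_0=0$. On fields $u=Pu$, the operator $S=\frac12\sum_mL_m^2$ is the Fourier multiplier
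$$S(n)=-\frac12\sum_k\theta_k^2\,|P_kn|^2\times\begin{cases}P_nP_{n+k}P_n,&\beta=0,\\ P_n,&\beta=1.\end{cases} \tag{4}$$

To see this, put $\xi_\pm=e\exp(\pm ik\cdot x)$. A cosine–sine pair contributes $\frac12\theta_k^2(L_{\xi_-}L_{\xi_+}+L_{\xi_+}L_{\xi_-})$ to $S$. For $\beta=0$, (4) follows at once from $e\cdot k=0$.

For $\beta=1$, the first bracket in (2) maps a curl-free field $w$ to $\nabla(\xi\cdot w)$, so the inner projection may be dropped. With $\xi_+$, this bracket maps $v\exp(in\cdot x)$ to $i[(e\cdot n)v+(e\cdot v)k]\exp(i(n+k)\cdot x)$. Applying it next with $\xi_-$ gives $-(e\cdot n)^2v\exp(in\cdot x)$. This proves (4). The same formula holds for the sum over any range of $|k|$.

**Solutions.** By the second formula in (2),
$$|\widehat{L_mu}(n)|\le C\theta_{k_m}\sum_\pm|n\pm k_m|\,|\hat u(n\pm k_m)|.$$
Since $\theta_k^2|k|^2\le\alpha/|k|$, it follows that for $J\ge\frac12$
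$$\sum_{|k_m|>J}|\widehat{L_mu}(n)|^2\le C_n\,\alpha J^{-1}\|u\|_2^2. \tag{5}$$

For progressively measurable $f=Pf$, consider the linear equation
$$du=(\nu\Delta u+Su+f)\,dt-\sum_mL_mu\,dB^m,\qquad u(0)=u_0. \tag{L}$$
Let $\sigma$ be a stopping time. A *(weak) solution on $[0,\sigma]$* is a real process $u=Pu$ such that:

- its Fourier coefficients are continuous and adapted;
- $\int_0^{\sigma\wedge T}\|u\|_2^2\,dt<\infty$ a.s. for all $T$;
- (L) holds for each Fourier coefficient at all finite times $t\le\sigma$.

By (5) the stochastic integrals are well defined. Equation (1) means (L) with $f=-P\operatorname{div}(u\otimes u)$. For smooth solutions and $K<\infty$, this is the classical Stratonovich equation.

**Littlewood–Paley notation.** The letters $\lambda,\mu,\Lambda$ denote elements of $\{1,2,4,\dots\}$. Fix a smooth radial nonincreasing $\chi$, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. Let $\Delta_\lambda$ have symbol $\chi(z/\lambda)-\chi(2z/\lambda)$. For mean-zero $u$, write $u_\lambda=\Delta_\lambda u$ and $u_{\le\Lambda}=\sum_{\lambda\le\Lambda}u_\lambda$.

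For even $q\ge2$ set
$$\Phi(v)=\sum_j(v^j)^q,\qquad \|v\|_q^q=\int\Phi(v),\qquad \|u\|_{B^r_q}^q=\sum_\lambda\lambda^{rq}\|u_\lambda\|_q^q .$$
Thus $B_2^r=H^r$. We use Bernstein's inequalities, the boundedness of $P$ on $L^q$, and the following standard kernel bound.

> **(M)** If a symbol $\pi$ is supported in $|z|\le4\lambda$ and $|\nabla^j\pi|\le A\lambda^{-j}$ for $0\le j\le 2d$, then its multiplier has norm at most $CA$ on $L^q$.

We also need the known inequality (see [Pl])
$$\int\Phi'(u_\lambda)\cdot\Delta u_\lambda\le-c\lambda^2\|u_\lambda\|_q^q. \tag{6}$$
To prove it, write a component $g$ of $u_\lambda$ as $\operatorname{div}G$ with $\|G\|_q\le C\lambda^{-1}\|g\|_q$. Then
$$\int g^q=-(q-1)\int g^{q-2}\nabla g\cdot G\le C\lambda^{-1}\Big(\int g^{q-2}|\nabla g|^2\Big)^{1/2}\|g\|_q^{q/2},$$
and (6) follows by integration by parts.

Finally, put
$$\rho_\lambda=\lambda^{2-2\alpha},\qquad a_\lambda=\|u_\lambda\|_q,\qquad A_\lambda=\sum_\mu\min\Big\{\frac\mu\lambda,\Big(\frac\lambda\mu\Big)^{1/2}\Big\}\,a_\mu\ \ge a_\lambda .$$
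Young's inequality for sequences gives, for $0\le r<1$,
$$\sum_\lambda\lambda^{rq}A_\lambda^q\le C(1-r)^{-q}\|u\|_{B_q^r}^q. \tag{7}$$

## 3. The estimate for one frequency block

**Lemma 4.** Let $q\ge2$ be even and let $u$ solve (L). For each $\lambda$ there is a continuous local martingale $M_\lambda$ such that
$$d\,a_\lambda^q\le\Big(-c\rho_\lambda a_\lambda^q+C\alpha\rho_\lambda A_\lambda^q+q\,a_\lambda^{q-1}\|f_\lambda\|_q\Big)dt+dM_\lambda,\qquad d\langle M_\lambda\rangle\le C\rho_\lambda a_\lambda^qA_\lambda^q\,dt .$$
The constants $c,C>0$ depend only on $d$ and $q$.

**Proof.** Write $v=u_\lambda$ and $g_m=\Delta_\lambda L_mu$. The quantity $a_\lambda^q$ is a polynomial in finitely many Fourier coefficients. By Itô's formula its drift is
$$\int\Phi'(v)\cdot(\nu\Delta v+f_\lambda)+\frac12\sum_m\int\Big(\Phi'(v)\cdot\Delta_\lambda L_m^2u+\Phi''(v)[g_m,g_m]\Big), \tag{8}$$
and its martingale part is
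$$dM_\lambda=-\sum_m\Big(\int\Phi'(v)\cdot g_m\Big)dB^m.$$
Call $m$ *low* if $|k_m|\le\lambda/8$, and *high* otherwise.

**Step 1: low modes.** Fix a low $m$, with wave vector $k$ and direction $e\perp k$. Put $D=\xi_m\cdot\nabla$ and $Vw=\sum_jw^j\nabla\xi_m^j$, so that $L_m=P(D+\beta V)$. For an operator $T$ define
$$T^\sharp=[TP,D]+\beta\,TPV .$$
Whenever $w=Pw$, we have $TL_mw=D\,Tw+T^\sharp w$. Let $T_0=\Delta_\lambda$, $T_1=T_0^\sharp$ and $T_2=T_1^\sharp$. Then
$$g_m=Dv+T_1u,\qquad \Delta_\lambda L_m^2u=D^2v+2DT_1u+T_2u . \tag{9}$$

We claim that
$$\|T_\ell u\|_q\le C(\theta_k|k|)^\ell A_\lambda,\qquad \ell=1,2. \tag{10}$$
We show by induction that $T_\ell$, for $\ell\le2$, is a sum of boundedly many operators $\exp(iNk\cdot x)\,\pi(-i\nabla)$ with $N\in\mathbb Z$, where the matrix symbol $\pi$ has two properties:

- it is supported within distance $\ell|k|$ of the annulus $\{\lambda/2\le|z|\le2\lambda\}$;
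- $|\nabla^j\pi|\le C_j(\theta_k|k|)^\ell\lambda^{-j}$ for all $j\ge0$.

This is true for $\ell=0$. The supports lie in $\{\lambda/4\le|z|\le4\lambda\}$, so multiplying on the right by $P$ preserves both properties. Multiplying on the right by $V$ shifts the symbol by $\pm k$ and multiplies it by a constant matrix of size $O(\theta_k|k|)$.

The operator $D$ is a combination of the two operators $\exp(\pm ik\cdot x)\,e\cdot\nabla$, with coefficients of size at most $\theta_k$. Since $e\cdot k=0$, the commutator of $\exp(iNk\cdot x)\,\pi(-i\nabla)$ with either of them equals $\exp(i(N\pm1)k\cdot x)\,\pi_\pm(-i\nabla)$, where
$$\pi_\pm(z)=i(e\cdot z)\big(\pi(z\pm k)-\pi(z)\big).$$
The difference gains a factor $|k|/\lambda$, and $e\cdot z$ costs a factor $\lambda$. This completes the induction. Since $T_\ell u$ involves only the $u_\mu$ with $\lambda/8\le\mu\le8\lambda$, (M) gives (10).

Because $\operatorname{div}\xi_m=0$, we have
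$$\int\Phi'(v)\cdot Dv=0,\qquad \int\Phi'(v)\cdot Dw=-\int\Phi''(v)[Dv,w].$$
When we insert (9), every term containing $D$ cancels:
$$\int\Phi'(v)\cdot\Delta_\lambda L_m^2u+\Phi''(v)[g_m,g_m]=\int\Phi'(v)\cdot T_2u+\Phi''(v)[T_1u,T_1u],$$
$$\int\Phi'(v)\cdot g_m=\int\Phi'(v)\cdot T_1u .$$
By (10), Hölder's inequality and (3), the low modes contribute at most $C\alpha\rho_\lambda A_\lambda^q$ to (8). They contribute at most $C\alpha\rho_\lambda a_\lambda^{2q-2}A_\lambda^2$ to $d\langle M_\lambda\rangle/dt$.

**Step 2: the square function of the high modes.** We claim that
$$\Big\|\Big(\sum_{m\text{ high}}|g_m|^2\Big)^{1/2}\Big\|_q\le C(\alpha\rho_\lambda)^{1/2}A_\lambda . \tag{11}$$
Each high mode lies in a shell $I_\mu=\{m:\mu/2<|k_m|\le\mu\}$ with $\mu\ge\lambda/4$. For $m\in I_\mu$, the field $g_m$ depends only on the frequencies of $u$ of size at most $2\lambda+\mu\le9\mu$. By the second formula in (2),
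$$g_m(x)=\int G(x-y)\,W(y)\,\xi_m(y)\,dy .$$
Here $G$ is the kernel of $\Delta_\lambda P$, so $\|G\|_2^2\le C\lambda^d$. The matrix $W$ does not depend on $m\in I_\mu$, and $|W|\le C|\nabla u_{\le16\mu}|$.

The fields $\xi_m/\theta_{k_m}$ are orthonormal. For each $x$, Bessel's inequality therefore gives
$$\sum_{m\in I_\mu}|g_m(x)|^2\le C\alpha\mu^{-d-2\alpha}\,\big(|G|^2*|W|^2\big)(x).$$
By Young's inequality in $L^{q/2}$,
$$\Big\|\Big(\sum_{m\in I_\mu}|g_m|^2\Big)^{1/2}\Big\|_q\le C\alpha^{1/2}\lambda^{-\alpha}\Big(\frac\lambda\mu\Big)^{d/2}\sum_{\mu'\le16\mu}\mu'a_{\mu'} .$$
Sum over $\mu\ge\lambda/4$. Since $d\ge3$, the result is at most
$$C\alpha^{1/2}\lambda^{-\alpha}\sum_{\mu'}\min\{1,(\lambda/\mu')^{3/2}\}\,\mu'a_{\mu'}=C\alpha^{1/2}\lambda^{1-\alpha}A_\lambda ,$$
which is (11).

Hence the high-mode terms with $\Phi''$ in (8) total at most $C\alpha\rho_\lambda A_\lambda^q$. By Minkowski's and Hölder's inequalities, the high modes contribute at most $C\alpha\rho_\lambda a_\lambda^{2q-2}A_\lambda^2$ to $d\langle M_\lambda\rangle/dt$. Since $a_\lambda\le A_\lambda$, the bound on $\langle M_\lambda\rangle$ follows.

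**Step 3: the corrector of the high modes.** Let $\Theta_\lambda=\sum_{|k|>8\lambda}\theta_k^2$. We claim that
$$\frac12\sum_{m\text{ high}}\Delta_\lambda L_m^2u=\frac{c_\beta}2\,\Theta_\lambda\,\Delta v+E,\qquad \|E\|_q\le C\alpha\rho_\lambda a_\lambda . \tag{12}$$
By (4) the left side equals $\frac12\sum_{m\text{ high}}L_m^2v$. For $\lambda/8<|k_m|\le8\lambda$ we have $\|L_m^2v\|_q\le C\theta_{k_m}^2|k_m|^2a_\lambda$. By (3), these terms go into $E$.

For $|k|>8\lambda$ we use the symbol (4), smoothly localized to $\lambda/4\le|z|\le4\lambda$. On that set,
$$|\nabla_z^j(P_{z+k}-P_k)|\le C_j\frac{\lambda}{|k|}\lambda^{-j}\qquad(j\ge0).$$
By (M) and (3), we may replace $P_{n+k}$ by $P_k$ and put the error into $E$.

The summand in (4) is now $\theta_k^2$ times a polynomial of degree at most four in $y=k/|k|$. Its coefficients are smooth and homogeneous of degree two in $n$. For a monomial $\psi(y)$ with spherical mean $\bar\psi$,
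$$\Big|\sum_{8\lambda<|k|\le K}|k|^{-d-2\alpha}\big(\psi(k/|k|)-\bar\psi\big)\Big|\le C\lambda^{-1-2\alpha}.$$
Indeed, the corresponding integral vanishes. The summand has gradient $O(|k|^{-d-1-2\alpha})$, and the unit cubes meeting a boundary sphere of radius $R\ge8\lambda$ contribute $O(R^{-1-2\alpha})$.

So by (M) we may also replace the polynomial by its spherical mean. The spherical means of $yy^T$ and of $(y\cdot n)^2yy^T$ are $I/d$ and $(|n|^2I+2nn^T)/(d(d+2))$. Hence the mean of $|P_yn|^2P_n$ is $c_1|n|^2P_n$, and the mean of $|P_yn|^2P_nP_yP_n$ is $c_0|n|^2P_n$. This proves (12).

**Step 4: conclusion.** By (3) and admissibility,
$$c\lambda^{-2\alpha}\le\alpha\sum_{|k|>8\lambda}|k|^{-d-2\alpha}\le\Theta_\lambda+CK^{-2\alpha}\le\Theta_\lambda+C\nu .$$
Therefore (6) gives
$$\Big(\nu+\frac{c_\beta}2\Theta_\lambda\Big)\int\Phi'(v)\cdot\Delta v\le-c\rho_\lambda a_\lambda^q.$$
The term $E$ contributes at most $C\alpha\rho_\lambda a_\lambda^q$ to (8), and $f_\lambda$ contributes at most $qa_\lambda^{q-1}\|f_\lambda\|_q$. ∎

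## 4. Maximal regularity, uniformly in the viscosity

Let $q\ge2$ be even and $r\in(0,1)$, or let $(q,r)=(2,0)$. For $\zeta\ge0$ set
$$s=r-\frac{2-2\alpha}q,\qquad \mathcal X=B_q^s,\qquad \mathcal Y=B_q^r,\qquad [f]_\zeta^q=\sum_\lambda\lambda^{sq}(\rho_\lambda+\zeta)^{1-q}\|f_\lambda\|_q^q .$$
Note that $\lambda^{sq}\rho_\lambda=\lambda^{rq}$. We assume $\alpha\le(1-r)/4$. Then
$$[f]_\zeta\le\|f\|_{B_q^{r-2+2\alpha}},\qquad [P\operatorname{div}F]_\zeta\le\epsilon(\zeta)\|F\|_q, \tag{13}$$
where
$$\epsilon(\zeta)^q=C\sum_\lambda\lambda^{-q(1-r)/2}\Big(\frac{\lambda^2}{\lambda^2+\zeta}\Big)^{q-1}.$$
This is finite for all $\zeta\ge0$ and tends to $0$ as $\zeta\to\infty$.

**Proposition 5.** There are $\alpha_1,b,C>0$, depending only on $d,q,r$, such that the following holds for $\alpha\le\alpha_1$.

(i) Let $u$ solve (L) on $[0,\sigma]$, with $\int_0^{\sigma\wedge T}\|u\|_{\mathcal Y}^q\,dt<\infty$ a.s. for all $T$. Let $\zeta\ge0$, and let a tilde denote multiplication by $e^{(b-\zeta)t}$. Then
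$$\sum_\lambda\lambda^{sq}\,\mathbb E\sup_{t\le\sigma}\|\tilde u_\lambda\|_q^q+\mathbb E\int_0^\sigma\|\tilde u\|_{\mathcal Y}^q\,dt\le C\|u_0\|_{\mathcal X}^q+C\,\mathbb E\int_0^\sigma[\tilde f]_\zeta^q\,dt . \tag{14}$$
In particular, the right side bounds $\mathbb E\sup_{t\le\sigma}\|\tilde u\|_{\mathcal X}^q$.

(ii) Suppose $u_0\in\mathcal X$ and $\mathbb E\int_0^T[f]_0^q\,dt<\infty$ for all $T$. Then (L) has a global solution that lies in $L^q(\Omega\times(0,T);\mathcal Y)$ for all $T$ and has continuous paths in $\mathcal X$.

For $(q,r)=(2,0)$ we have $\mathcal Y=L^2$, so (i) applies to every weak solution. Hence, for small $\alpha$, weak solutions of (L) are unique on any interval $[0,\sigma]$.

**Proof of (i).** We may assume that the right side of (14) is finite. By stopping and monotone convergence, we may also assume that $\sigma$ and $\int_0^\sigma\|u\|_{\mathcal Y}^q\,dt$ are bounded. Take $b=c/(2q)$, with $c$ from Lemma 4. Since $\rho_\lambda\ge1$, that lemma and Young's inequality give
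$$d\tilde a_\lambda^q+c'(\rho_\lambda+\zeta)\tilde a_\lambda^q\,dt\le\Gamma_\lambda\,dt+dM'_\lambda,$$
where
$$\Gamma_\lambda=C\alpha\rho_\lambda\tilde A_\lambda^q+C(\rho_\lambda+\zeta)^{1-q}\|\tilde f_\lambda\|_q^q,\qquad d\langle M'_\lambda\rangle\le C\rho_\lambda\tilde a_\lambda^q\tilde A_\lambda^q\,dt.$$

Localize $M'_\lambda$, take expectations, and remove the localization. Multiply by $\lambda^{sq}$ and sum over $\lambda$. By (7),
$$c'\,\mathbb E\int_0^\sigma\|\tilde u\|_{\mathcal Y}^q\le\|u_0\|_{\mathcal X}^q+C\alpha\,\mathbb E\int_0^\sigma\|\tilde u\|_{\mathcal Y}^q+C\,\mathbb E\int_0^\sigma[\tilde f]_\zeta^q . \tag{15}$$
The constants do not depend on $\alpha$. For small $\alpha$ we absorb the middle term, which bounds the second term of (14).

Next, the Burkholder–Davis–Gundy inequality gives, under localization,
$$\mathbb E\sup|M'_\lambda|\le\frac12\,\mathbb E\sup\tilde a_\lambda^q+C\,\mathbb E\int_0^\sigma\rho_\lambda\tilde A_\lambda^q .$$
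Hence
$$\mathbb E\sup_{t\le\sigma}\tilde a_\lambda^q\le2a_\lambda(0)^q+C\,\mathbb E\int_0^\sigma(\Gamma_\lambda+\rho_\lambda\tilde A_\lambda^q).$$
Multiply by $\lambda^{sq}$ and sum. Then (7) and the bound just proved give (14).

**Proof of (ii).** First suppose $K<\infty$, so that $\nu>0$. In this paragraph constants may depend on $\alpha,\nu,K$ and an integer $N\ge0$. Leibniz' rule and $\operatorname{div}\xi_m=0$ give, for smooth $v=Pv$ and $w=Pw$,
$$|\langle L_mv,w\rangle_{H^N}+\langle v,L_mw\rangle_{H^N}|\le C\|v\|_{H^N}\|w\|_{H^N}.$$
Taking $v=L_mw$, we obtain
$$2\langle(\nu\Delta+S)w,w\rangle_{H^N}+\sum_m\|L_mw\|_{H^N}^2\le-\nu\|w\|_{H^{N+1}}^2+C\|w\|_{H^N}^2 .$$
The variational existence theorem for coercive equations [LR, Theorem 4.2.4] therefore gives the following.

> **(V)** If $K<\infty$, $u_0\in H^N$ and $f\in L^2(\Omega\times(0,T);H^{N-1})$, then (L) has a solution in $L^2(\Omega\times(0,T);H^{N+1})$ with paths in $C([0,T];H^N)$.

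In the general case, for dyadic $J$, replace $(\nu,K,u_0,f)$ by
$$\big(\nu+J^{-2\alpha},\ \min\{K,J\},\ (u_0)_{\le J},\ f_{\le J}\big).$$
The new pair is admissible. By (V) and uniqueness, there is a solution $u^J$ with continuous paths in every $H^N$. By (i), the $u^J$ are bounded in the reflexive space $L^q(\Omega\times(0,T);\mathcal Y)$ for each $T$. Let $u$ be a weak limit along a diagonal subsequence.

Fix $n$. The right side of the integral equation for $\hat u^J(n)$ is a bounded affine function of $u^J\in L^2(\Omega\times(0,T);L^2)$, with values in $L^2(\Omega\times(0,T))$. By (4) and (5), these affine maps converge in norm to the one for (L). So $u$ satisfies the integral equations almost everywhere. Redefining each $\hat u(n)$ by its right side gives a solution.

Finally, each $u_\lambda$ is continuous in time. By (14), $\sum_\lambda\lambda^{sq}\sup_{t\le T}\|u_\lambda\|_q^q<\infty$ a.s. Hence $u$ is continuous in $\mathcal X$. ∎

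**Remark 6.** Let $(q,r)=(2,0)$. Add to (L) a term $\sum_{|k_m|>K}G_m\,dB^m$, driven by Brownian motions that do not occur in (L). There are no cross variations. So the drift (8) only gains the term $\sum_m\|\Delta_\lambda G_m\|_2^2$, and (15) holds with $\mathbb E\int_0^\sigma\sum_m\|\tilde G_m\|_{\mathcal X}^2\,dt$ added on the right.

## 5. Proof of Theorem 1

Fix $r\in(\gamma,\gamma')$ and an even $q\ge p$ such that $\gamma_1:=r-(d+2)/q>\gamma$. From now on $\mathcal X$, $\mathcal Y$ and $b$ refer to this pair $(q,r)$. By Bernstein's inequality,
$$c\|u\|_{C^{\gamma_1}}\le\|u\|_{\mathcal X}\le\|u\|_{\mathcal Y}\le C\|u\|_{C^{\gamma'}} . \tag{16}$$
Choose $\alpha_0<\gamma/2$ so small that (13) and Proposition 5 hold both for $(q,r)$ and for $(2,0)$.

### Part (a)

For $R\in\mathbb N$, let $\pi_R$ be the nearest-point projection of $\mathbb R^d$ onto the closed ball of radius $R$. Put $N_R(v)=\pi_R(v)\otimes\pi_R(v)$. This map is $CR$-Lipschitz and vanishes at $0$. Let $(1_R)$ denote equation (L) with $f=-P\operatorname{div}N_R(u)$.

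Consider the Banach space of progressively measurable $v$ with norm
$$\Big(\mathbb E\int_0^\infty e^{q(b-\zeta)t}\|v\|_q^q\,dt\Big)^{1/q}.$$
Map $v$ to the solution of (L) with $f=-P\operatorname{div}N_R(v)$. By Proposition 5 and (13), this maps the space to itself with Lipschitz constant $CR\,\epsilon(\zeta)$. That constant is at most $\frac12$ for large $\zeta=\zeta(R)$. The fixed point $u^R$ solves $(1_R)$, is continuous in $\mathcal X$, and satisfies
$$\mathbb E\sup_{t\le T}\|u^R\|_{\mathcal X}^q+\mathbb E\int_0^T\|u^R\|_{\mathcal Y}^q\,dt\le C_{R,T}\|u_0\|_{\mathcal X}^q, \tag{17}$$
uniformly in $\alpha,\nu,K$.

Now let $v$ be any weak solution of $(1_R)$ on $[0,\sigma]$, and put $w=v-u^R$. Stop so that $\sigma$ and $\int_0^\sigma\|w\|_2^2\,dt$ are bounded. Then (13) and (14) for the pair $(2,0)$ give
$$\mathbb E\int_0^\sigma\|\tilde w\|_2^2\le CR^2\epsilon(\zeta)^2\,\mathbb E\int_0^\sigma\|\tilde w\|_2^2 .$$
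Taking $\zeta$ large shows that $w=0$.

For $R>\|u_0\|_\infty$, let $\tau_R=\inf\{t:\|u^R(t)\|_\infty\ge R\}$, which is positive. If $R'>R$, then $u^R$ solves $(1_{R'})$ on $[0,\tau_R]$, so $u^{R'}=u^R$ there. Thus $\tau_R$ increases with $R$, strictly while it is finite. Set $\tau=\lim_R\tau_R$, and $u=u^R$ on $[0,\tau_R]$. This solves (1), and it is unbounded if $\tau<\infty$.

Let $v$ be a bounded weak solution of (1) on $[0,\sigma]$. It solves $(1_R)$ up to the stopping time $\sigma\wedge\inf\{t\le\sigma:\|v(t)\|_\infty>R\}$, so it equals $u^R$ until then. On the event $\{\sup_{t\le\sigma}\|v\|_\infty<R\}$, this gives $\sigma<\tau_R$ and $v=u$ on $[0,\sigma]$. Let $R\to\infty$.

### A decay estimate

We may assume $u_0\ne0$. For $M>\|u_0\|_{\mathcal X}$ define
$$\sigma_M=\inf\{t<\tau:\ e^{bt}\|u(t)\|_{\mathcal X}\ge M\},\qquad\inf\emptyset=\infty .$$
By (a) and (16), $\sigma_M=\infty$ implies $\tau=\infty$. Also $u=u^R$ on $[0,\sigma_M]$ for a deterministic $R$.

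**Lemma 7.** There are $\delta>0$ and $C_*>1$ with the following property. Let $\mathbb Q$ be a probability measure equivalent to $\mathbb P$. Suppose that on $[0,\sigma_M]$ the process $u$ solves (L), driven by independent $\mathbb Q$-Brownian motions, with $f=P\operatorname{div}F$ and $\|F\|_q\le\delta\|u\|_{\mathcal X}$. Then
$$\mathbb Q(\sigma_M<\infty)\le\big(C_*\|u_0\|_{\mathcal X}/M\big)^q .$$

**Proof.** The pathwise integrability required in Proposition 5(i) holds by (17) and the equivalence of the measures. Apply (14) under $\mathbb Q$ on $[0,\sigma_M\wedge T]$, with $\zeta=0$. By (13), the forcing term is at most
$$C\delta^q\,\mathbb E_{\mathbb Q}\int_0^{\sigma_M\wedge T}\|\tilde u\|_{\mathcal X}^q\,dt.$$
This is finite, and for small $\delta$ it is absorbed on the left. Hence $M^q\,\mathbb Q(\sigma_M\le T)\le C\|u_0\|_{\mathcal X}^q$ for every $T$. ∎

### Part (b)

Take $\mathbb Q=\mathbb P$, $F=-u\otimes u$ and $M=C_*\varepsilon^{-1/p}\|u_0\|_{\mathcal X}$. On $[0,\sigma_M]$ we have $\|F\|_q\le CM\|u\|_{\mathcal X}$. The hypothesis of (b), with a large enough constant, ensures that $CM\le\delta$. Lemma 7 gives $\mathbb P(\sigma_M<\infty)\le\varepsilon^{q/p}\le\varepsilon$. Now use (16).

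### Part (c)

We shift the noise so that it cancels the advection by the low frequencies of $u$. Take $M=2C_*\|u_0\|_{\mathcal X}$, and let $\Lambda$ be a dyadic number to be chosen. Put $h=u_{\le\Lambda}\mathbf 1_{t\le\sigma_M}$.

Since $K=\infty$, the fields $\xi_m/\theta_{k_m}$ form an orthonormal basis of $PL^2$. Thus $h=\sum_mh_m\xi_m$ is a finite sum, and
$$\int_0^\infty\sum_mh_m^2\,dt\le\alpha^{-1}(2\Lambda)^{d+1}\int_0^{\sigma_M}\|u\|_2^2\,dt\le C\alpha^{-1}\Lambda^{d+1}M^2=:I .$$
Define
$$Z=\exp\Big(-\sum_m\int_0^\infty h_m\,dB^m-\frac12\int_0^\infty\sum_mh_m^2\,dt\Big).$$
Because $I$ is deterministic, $\mathbb Q=Z\,\mathbb P$ is a probability measure equivalent to $\mathbb P$, and $\mathbb EZ^2\le e^I$. By Girsanov's theorem, the processes $B^m+\int_0^\cdot h_m\,dt$ are independent $\mathbb Q$-Brownian motions. With respect to them, $u$ solves (L) on $[0,\sigma_M]$ with
$$f=-P\operatorname{div}(u\otimes u)+L_hu=-P\sum_j\partial_j\big((u^j-h^j)u\big)+\beta P\sum_ju^j\nabla h^j .$$
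In the first term, $\|u-h\|_\infty\le C\Lambda^{-\gamma}\|u\|_{C^\gamma}$.

For the second term we use an increment formula in the spirit of [CET]. Write $h=\eta*u$, where $\eta(y)=\Lambda^d\eta_1(\Lambda y)$ and $\eta_1$ is the even Schwartz function with Fourier transform $\chi$. Put $w_y(x)=|u(x-y)-u(x)|^2$. Expanding the square gives
$$\int_{\mathbb R^d}\nabla\eta(y)\,w_y\,dy=\nabla(\eta*|u|^2)-2\sum_ju^j\nabla h^j .$$
Now $\nabla\eta$ is odd and $w_{-y}(x)=w_y(x+y)$. So, as a distribution, the left side also equals
$$\frac12\int\nabla\eta(y)\big(w_y(x)-w_y(x+y)\big)dy=-\frac12\sum_j\partial_j\int\!\!\int_0^1y_j\nabla\eta(y)\,w_y(x+ty)\,dt\,dy .$$
The double integral is bounded by $C\Lambda^{-2\gamma}\|u\|_{C^\gamma}^2$.

Since $P$ annihilates gradients, we conclude that $f=P\operatorname{div}F$ with
$$\|F\|_q\le C\Lambda^{-\gamma}M\|u\|_{\mathcal X}\qquad\text{on }[0,\sigma_M].$$
Let $\Lambda$ be the least dyadic number with $C\Lambda^{-\gamma}M\le\delta$, so that $\Lambda\le C(1+M)^{1/\gamma}$. By Lemma 7 and the Cauchy–Schwarz inequality,
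$$\tfrac14\le\mathbb Q(\sigma_M=\infty)^2\le e^I\,\mathbb P(\sigma_M=\infty)\le e^I\,\mathbb P(\tau=\infty).$$
This is (c).

### Part (d)

Fix $R$ and $T$. Let $U$ solve (L) with $f=-\mathbf 1_{t\le\tau_R}P\operatorname{div}(u\otimes u)$. By uniqueness, $U=u$ on $[0,\tau_R]$.

Suppose that $U\in L^2(\Omega\times(t_0,T);H^N)$ for every $t_0>0$. This is true for $N=0$. The standard product estimate
$$\|u\otimes u\|_{H^N}\le C_N\|u\|_\infty\|u\|_{H^N}$$
gives $f\in L^2(\Omega\times(t_0,T);H^{N-1})$ for every $t_0>0$.

Let $\psi(t)$ be smooth and vanish near $0$. Then $\psi U$ solves (L) with zero datum and forcing $\psi f+\psi'U\in L^2(\Omega\times(0,T);H^{N-1})$. By (V) and uniqueness, $\psi U$ lies in $L^2(\Omega\times(0,T);H^{N+1})$ and is continuous in $H^N$.

Induction on $N$ proves smoothness for $t>0$. If $u_0$ is smooth, use the same argument with $t_0=0$, $\psi=1$ and datum $u_0$. ∎

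## 6. Proof of Theorem 2

Let $u^R$ solve $(1_R)$ with $(\nu,K)=(0,\infty)$. In (a), let $w=u^R-u'^R$, where $u'^R$ solves $(1_R)$ for the pair $(\nu,K)$. In (b), take $R>1+\sup_{t\le T}\|\bar u\|_\infty$ and let $w=u^R-\bar u$. We first show that in both cases
$$\mathbb E\int_0^T\|w\|_2^2\,dt\to0 . \tag{18}$$

**Case (a).** Let $S^K$ be the corrector with cutoff $K$, and $S$ the one without cutoff. Then $w$ solves (L) for the pair $(\nu,K)$, with zero datum, forcing
$$f=(S-S^K-\nu\Delta)u^R-P\operatorname{div}\big(N_R(u^R)-N_R(u'^R)\big),$$
and the additional noise $-\sum_{|k_m|>K}L_mu^R\,dB^m$.

By (3), (4) and admissibility, $|S(n)-S^K(n)|\le C\nu|n|^2$. Apply Remark 6 and (13), taking $\zeta$ large to absorb the nonlinear term. This gives
$$\mathbb E\int_0^T\|w\|_2^2\le C_{R,T}\,\mathbb E\int_0^T\Big(\nu^2\|u^R\|_{H^{2\alpha}}^2+\sum_{|k_m|>K}\|L_mu^R\|_{H^{\alpha-1}}^2\Big)dt .$$

Estimates (9)–(11) with $q=2$ give $\sum_m\|\Delta_\lambda L_mu\|_2^2\le C\lambda^2A_\lambda^2$. By (7),
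$$\sum_m\|L_mu\|_{H^{\alpha-1}}^2\le C\|u\|_{H^\alpha}^2.$$
We have $C^\gamma\subset H^{2\alpha}$, and $K\ge\nu^{-1/(2\alpha)}\to\infty$. So (17) and dominated convergence give (18).

**Case (b).** For fixed $\lambda$, comparison with an integral shows that $\Theta_\lambda\to|\mathbb S^{d-1}|/2$ as $\alpha\to0$. Any fixed finite set of modes contributes $O(\alpha)$ to $S(n)$. Hence (12) gives $S(n)\to-\bar\nu|n|^2P_n$ for each $n$. By (5) and (17), the martingale part of each Fourier coefficient of $u^R$ has expected quadratic variation $O(\alpha)$.

Let $\Pi$ be the orthogonal projection onto the frequencies $|n|\le\Lambda$. Itô's formula gives
$$\frac d{dt}\mathbb E\|\Pi w\|_2^2\le-2\bar\nu\,\mathbb E\|\nabla\Pi w\|_2^2+CR\,\mathbb E\big(\|\nabla\Pi w\|_2\|w\|_2\big)+o(1)\le CR^2\,\mathbb E\|w\|_2^2+o(1).$$
Here $o(1)\to0$ as $\alpha\to0$ with $\Lambda$ fixed, uniformly for $t\le T$. By (16) and (17), $\mathbb E\|w-\Pi w\|_2^2\le C\Lambda^{-2\gamma}$, with $C$ independent of $\alpha$ and $\Lambda$. Apply Gronwall's lemma, let $\alpha\to0$, and then let $\Lambda\to\infty$. This gives (18).

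**Conclusion in both cases.** Insert (18) into the equation for $\hat w(n)$. Using (5), Doob's inequality and the convergence of the symbols, we obtain $\mathbb E\sup_{t\le T}|\hat w(n)|^2\to0$ for each $n$. Moreover,
$$\|w-w_{\le\Lambda}\|_{C^\gamma}\le C\Lambda^{\gamma-\gamma_1}\|w\|_{\mathcal X}.$$
By (17), it follows that $\sup_{t\le T}\|w\|_{C^\gamma}\to0$ in probability.

In (b), the bound $\sup_{t\le T}\|w\|_\infty<1$ implies $T<\tau_R$, and the claim follows.

In (a), the same bound together with $T<\tau_{R-1}$ implies that neither truncation is active on $[0,T]$. The events $\{T<\tau_{R-1}\}$ increase to $\{T<\tau\}$ as $R\to\infty$, and the claim follows. ∎

## References

- [A1] A. Agresti, *Global smooth solutions by transport noise of 3D Navier–Stokes equations with small hyperviscosity*, arXiv:2406.09267.
- [A2] A. Agresti, *On the absence of blow-up in the 3D Navier–Stokes equations with transport noise*, arXiv:2607.15140.
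- [ABL] A. Agresti, F. Butori, E. Luongo, *Global smooth solutions by high mode Lie-transport noise for logarithmically hyperdissipative Navier–Stokes equations*, arXiv:2606.28575.
- [BG] M. Bagnara, L. Galeati, *Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise*, arXiv:2601.05982.
- [BGM] M. Bagnara, F. Grotto, M. Maurelli, *Anomalous regularization in Kazantsev–Kraichnan model*, arXiv:2411.09482.
- [BMX] M. Bagnara, M. Maurelli, F. Xu, *No blow-up by nonlinear Itô noise for the Euler equations*, Electron. J. Probab. 30 (2025).
- [CET] P. Constantin, W. E, E. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).
- [CFH] D. Crisan, F. Flandoli, D. Holm, *Solution properties of a 3D stochastic Euler fluid equation*, J. Nonlinear Sci. 29 (2019).
- [CI] P. Constantin, G. Iyer, *A stochastic Lagrangian representation of the three-dimensional incompressible Navier–Stokes equations*, Comm. Pure Appl. Math. 61 (2008).
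- [CM] M. Coghi, M. Maurelli, *Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity*, arXiv preprint (2023).
- [FL] F. Flandoli, D. Luo, *High mode transport noise improves vorticity blow-up control in 3D Navier–Stokes equations*, Probab. Theory Related Fields 180 (2021).
- [Ga] L. Galeati, *On the convergence of stochastic transport equations to a deterministic parabolic one*, Stoch. PDE Anal. Comput. 8 (2020).
- [GGM] L. Galeati, F. Grotto, M. Maurelli, *Anomalous regularization in Kraichnan's passive scalar model*, arXiv:2407.16668.
- [GK] K. Gawędzki, A. Kupiainen, *Anomalous scaling of the passive scalar*, Phys. Rev. Lett. 75 (1995).
- [GV] N. Glatt-Holtz, V. Vicol, *Local and global existence of smooth solutions for the stochastic Euler equations with multiplicative noise*, Ann. Probab. 42 (2014).
- [HLP] M. Hofmanová, T. Lange, U. Pappalettera, *Global existence and non-uniqueness of 3D Euler equations perturbed by transport noise*, Probab. Theory Related Fields 188 (2024).
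- [Ho] D. Holm, *Variational principles for stochastic fluid dynamics*, Proc. R. Soc. A 471 (2015).
- [IN] G. Iyer, A. Novikov, *The regularizing effects of resetting in a particle system for the Burgers equation*, Ann. Probab. 39 (2011), 1468–1501.
- [Is] P. Isett, *A proof of Onsager's conjecture*, Ann. of Math. 188 (2018).
- [JR] S. Jiao, M. Romito, *Delayed blow-up in 3D fluids via pseudo-transport noise*, arXiv:2605.28194.
- [LR] W. Liu, M. Röckner, *Stochastic Partial Differential Equations: An Introduction*, Springer, 2015.
- [Pl] F. Planchon, *Sur une inégalité de type Poincaré*, C. R. Acad. Sci. Paris Sér. I 330 (2000).
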